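\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\G{{\mathbb G}}
\def\V{{\mathbb V}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\Seg{{\mathcal S}}
\def\LG{{\mathfrak g}}
\def\dd{{\mathsf d}}
\def\DD{{\mathsf D}}
\def\Ex{{\mathbf E}}
\def\Prob{{\mathbf P}}
\def\Ad{{\rm Ad}}
\def\ins{\mathop{\rm int}}
\def\un{\underline}
\def\ov{\overline}
\def\epsilon{\varepsilon}
\def\pf{\noindent\textbf{Proof -- }}
\def\ppf#1{\noindent\textbf{Proof of #1 -- }}
\def\qed{\hfill$\square$\medskip}

\title{Large deviations for the Yang-Mills measure\\ at the critical modulus of continuity}
\author{Claude}
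\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the moduli of continuity for which the large deviation principle of L\'evy and Norris holds uniformly. Two gauge orbits are compared, in the best gauge, on the scale $\phi(r)$ along segments of length $r$ and on the scale $\psi(a)$ around triangles of area $a$. The principle holds in the resulting topology if and only if $\phi(r)\gtrsim r\log^{3/4}(1/r)$ and $\psi(a)\gtrsim\sqrt{a\log(1/a)}$. It follows that, on every compact oriented surface and every bundle, the Yang-Mills measure is carried by distributional connections of regularity $0^-$ and satisfies a large deviation principle in their orbit space.
\end{abstract}

\section*{Introduction}

The Yang-Mills measure $P_T$ on a compact surface, with compact structure group $G$, gives a meaning to the Gibbs weight $\exp(-S(\omega)/2T)$, where $S(\omega)$ is the squared $L^2$ norm of the curvature of a connection $\omega$. It is constructed as the law of a $G$-valued process $H$ indexed by paths, the random holonomy \cite{Driver,Sengupta,Levy,Levy2}. L\'evy and Norris \cite{LN} proved that, as $T$ tends to $0$, it satisfies a large deviation principle governed by $S$. Their topology is that of pointwise convergence, in which a neighbourhood constrains only finitely many paths. The corresponding theorem of Schilder for Brownian motion holds in the uniform norm, and even in H\"older norms \cite{BBK}.

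A stronger topology presupposes some regularity of $H$, and regularity depends on the gauge. On the torus, for simply connected $G$, Chevyrev \cite{Chevyrev} found a gauge in which the random connection has H\"older-Besov regularity $0^-$, like the Gaussian free field. Chandra, Chevyrev, Hairer and Shen \cite{CCHS} introduced spaces of connections whose integrals along segments of length $r$ are $O(r^\alpha)$, with $\alpha<1$, and Chevyrev and Shen \cite{CS} showed that they carry the measure on the torus. Chevyrev, Klose and Mohamed \cite{CKM} obtained this regularity on the unit square by means of the Coulomb gauge, and listed the case of a general surface as an open problem. On general surfaces, the measure has been realized as a random distribution in the rougher Morse gauge \cite{DN1,Morse}, where Dang and Nohra \cite{DN2} identified its weak limit as $T\to0$ for $G=SU(N)$. For the abelian model with a Higgs field, see \cite{Higgs}. We know of no large deviation principle for non-abelian $G$ in any of these spaces.

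In this paper we find exactly how strong the topology can be, in the scale of moduli of continuity. Set
$$\phi_*(r)=r\log^{3/4}(e+1/r),\qquad \psi_*(a)=\sqrt{a\log(e+1/a)}.$$
We prove that the principle of \cite{LN} remains true when holonomies are compared uniformly, up to gauge, on the scale $\phi_*$ along segments and on the scale $\psi_*$ around triangles. We also prove that it fails as soon as either modulus is replaced by one of smaller order. The surface, the group, the bundle and the boundary conditions are as general as in \cite{LN}. Along the way we show that $\sqrt T\phi_*$ is, up to constant factors, the exact modulus of continuity of $H$ in its best gauge. This gauge is more regular than the free field, for which the logarithm appears to the power $1$. We do not determine the constant factor, and we prove nothing about the Coulomb gauge.

The exponent $3/4$ is that of the matching theorem of Leighton and Shor \cite{LS}, see also \cite{Talagrand}. We use it in the Gaussian form given by Ding and Wirth \cite{DW}, which estimates the largest ratio between the white noise enclosed by a lattice loop and the length of that loop. Finer asymptotics for a continuum version of this scalar problem appear in \cite{COP}. The idea of fixing the gauge by induction on scales is Chevyrev's \cite{Chevyrev}, and that of controlling segments and triangles together comes from \cite{CCHS}. What is new in our construction is that each step crosses a whole block of scales, from $2^{-n}$ to $2^{-11n/10}$. Such a block is short enough for commutators to be negligible, and long enough for the Leighton-Shor estimate to be used without loss.

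There are four sections. The first defines the topologies and states the results. The second estimates the random holonomy along small loops, from above and from below, without choosing any gauge. The third proves the theorems and their corollaries, except for one deterministic proposition which converts bounds on loops into a gauge. That proposition is proved in the fourth section. An appendix contains an elementary coupling for the heat kernel.

\section{The large deviation principle and its topology}

\subsection{The Yang-Mills measures and the rate function}

We recall what we need from \cite{LN}, whose statements we number as in the arXiv version. Let $M$ be a compact connected oriented surface, possibly with boundary, with an area form $\sigma$. Let $G\neq\{1\}$ be a compact connected Lie group with Lie algebra $\LG$ and a bi-invariant metric of volume $1$. We write $d$ for the distance on $G$ and $\rho=d(1,\cdot)$. We shall often use the invariance of $\rho$ under conjugation and the inequality $d(gh,g'h')\leq d(g,g')+d(h,h')$. The Campbell-Hausdorff formula provides $\epsilon_0\in(0,1)$, smaller than half the injectivity radius of $G$, such that
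\begin{equation}\label{BCH}
\Big|\log(g_k\cdots g_1)-\sum_i\log g_i\Big|\leq C\Big(\sum_i\rho(g_i)\Big)^2
\qquad\text{if }\sum_i\rho(g_i)\leq\epsilon_0 .
\end{equation}

A \emph{path} is a finite concatenation of smoothly embedded arcs, and a path $w$ runs from $\un w$ to $\ov w$. Let $\M$ be the set of $G$-valued functions $f$ of paths such that $f(w^{-1})=f(w)^{-1}$ and $f(w_1w_2)=f(w_2)f(w_1)$. It is compact for the product topology. We give it the cylinder $\sigma$-field $\mathcal C$, and denote by $H$ the canonical process. A \emph{gauge transformation} is any map $j:M\to G$. It acts by $(j\cdot f)(w)=j(\ov w)^{-1}f(w)j(\un w)$.

Fix a principal $G$-bundle $P$ over $M$ and, for each component of $\partial M$, a conjugacy class of $G$. For $T>0$, let $P_T$ be the corresponding Yang-Mills measure on $(\M,\mathcal C)$. Consider a \emph{graph}, that is, a decomposition of $M$ into discs bounded by simple loops, with edges meeting at non-zero angles. The values of $H$ on its edges have the law
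$$Z_T^{-1}D_T(g)\,\nu(dg),$$
where $Z_T$ does not depend on the graph, and $D_T$ and $\nu$ are as follows. Let $p_t$ be the heat kernel of $G$.

If $M$ has a boundary, then $D_T(g)=\prod_Fp_{T\sigma(F)}(g(\partial F))$, a product over the faces. Under $\nu$, the interior edges and the boundary components are independent. Each interior edge is Haar distributed. Each boundary component carries the gauge-invariant probability for which its holonomy lies in the prescribed class, so that any proper subset of its edges is Haar distributed.

If $M$ is closed, then $\nu$ is the Haar measure. Let $\widetilde G$ be the universal cover of $G$, with heat kernel $\tilde p_t$ and distance to the unit $\tilde\rho$. The bundle is classified by an element $z$ of $\Pi=\ker(\widetilde G\to G)$. Call a family $(z_F)$ in $\Pi$ \emph{admissible} if its product is $z$. For any lift $\tilde g$ of $g$,
\begin{equation}\label{density}
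D_T(g)=\sum_{(z_F)\text{ admissible}}\ \prod_F\tilde p_{T\sigma(F)}(\tilde g(\partial F)z_F)\ \leq\ \prod_Fp_{T\sigma(F)}(g(\partial F)).
\end{equation}

In both cases, $H(w_n)\to H(w)$ in probability whenever $w_n\to w$ uniformly and in length, with fixed endpoints.

Choose a set-theoretic section $s$ of $P$. Read in $s$, the holonomy of an $H^1$ connection $\omega$ on $P$ is an element of $\M$. We say that this element and its gauge transforms have \emph{energy} $S(\omega)$, and we write $S_U(\omega)$ for the energy carried by $U\subset M$. We use the following two facts.

\begin{itemize}
\item[(E)] \cite[Proposition 2.5]{LN}, after Sengupta \cite{SenguptaIE}. If $f$ is the holonomy of $\omega$ and $U$ is a disc bounded by a simple loop, then $\rho(f(\partial U))^2\leq\sigma(U)S_U(\omega)$.
\item[(M)] \cite[Proposition 3.9]{LN}. Any values $g$ on the edges of a graph which satisfy the boundary conditions are, up to gauge, the holonomies of a Lipschitz connection on $P$ of energy $\sum_F\rho(g(\partial F))^2/\sigma(F)$ if $M$ has a boundary, and of energy $\min_{(z_F)}\sum_F\tilde\rho(\tilde g(\partial F)z_F)^2/\sigma(F)$ if $M$ is closed. The minimum is over admissible families.
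\end{itemize}

Set $I^{\rm YM}(f)=\frac12S(\omega)$ if $f$ is, up to gauge, the holonomy of an $H^1$ connection $\omega$ on $P$ which satisfies the boundary conditions, and $I^{\rm YM}(f)=\infty$ otherwise. Set $I_0=\min I^{\rm YM}$ and $I=I^{\rm YM}-I_0$. We say that the large deviation principle holds for a topology on $\M$ if, for every $E\in\mathcal C$,
\begin{equation}\label{LDP}
-\inf_{E^\circ}I\leq\liminf_{T\to0}T\log P_T(E)\leq\limsup_{T\to0}T\log P_T(E)\leq-\inf_{\ov E}I,
\end{equation}
the interior and the closure being taken in that topology.

\begin{theorem}[L\'evy and Norris {\cite[Theorems 1.15, 1.16]{LN}}]\label{thm:LN}
For the product topology, $I$ is lower semicontinuous and (\ref{LDP}) holds. Moreover, $T\log Z_T\to-I_0$.
\end{theorem}

\begin{remark}\rm
The theorem is stated in \cite{LN} with $I^{\rm YM}$ in place of $I$. The constant $I_0$ has to be subtracted, as one sees by taking $E=\M$ for a non-trivial circle bundle, where $I_0>0$. It is lost in Propositions 3.2 and 3.4 of \cite{LN}, where $Z_T$ is discarded. The proofs of these propositions give the principle for the unnormalized measures $D_T\,d\nu$. Taking total masses and using their Proposition 3.8 gives $T\log Z_T\to-I_0$. The remaining steps of \cite{LN} carry an additive constant through unchanged.
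\end{remark}

\subsection{Segments, triangles and grids}\label{sec:grids}

The measures $P_T$ involve no metric on $M$, so we may choose a convenient one. Take a metric of constant curvature for which $\partial M$ is geodesic, and write $|xy|$ for the distance. Multiply it by a constant so large that every ball of radius $10$ is convex and is sent, by a chart of bounded distortion, onto a convex subset of the plane, with geodesics becoming straight lines. Such \emph{projective charts} come from the central projection of the sphere or from the Klein model. We write $[x,y]$ for the geodesic segment between nearby points. A triangle $\Delta=(x,y,z)$ has boundary $\partial\Delta=[x,y][y,z][z,x]$ and area $|\Delta|=\sigma(\Delta)$. Its \emph{size} is the length of its longest side. For every $f\in\M$,
\begin{equation}\label{tri}
d\big(f([x,z]),f([x,y][y,z])\big)=\rho(f(\partial\Delta)),
\end{equation}
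and this number is zero if $\Delta$ is degenerate.

Triangulate $M$ by geodesic triangles of size at most $1/10$. Cut each of them into three convex quadrilaterals, by joining the midpoints of its sides to a point inside the triangle that these midpoints span. In each quadrilateral, divide every side into $2^n$ equal parts and join corresponding points of opposite sides by geodesics. This defines nested graphs $\G_n=(\V_n,\E_n,\F_n)$, $n\geq0$, listed by vertices, edges and faces. In each quadrilateral, $\G_n$ is the image of the dyadic grid of the unit square under a fixed diffeomorphism. Hence its edges have length of order $2^{-n}$, its faces have area of order $4^{-n}$, and vertices at distance $O(2^{-n})$ are joined by $O(1)$ edges.

Set $\V=\bigcup_n\V_n$. For $x\in\V$, let $x_n$ be a nearest point of $\V_n$. Then $|xx_n|\leq C2^{-n}$, and $x_n=x$ for large $n$. Let $\Seg$ be the countable set of segments of length at most $1$ with distinct endpoints in $\V$.

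The letters $c,C$ denote positive constants which depend only on $M$, $\sigma$, $G$ and the choices just made.

\subsection{Distances between gauge orbits}

A \emph{modulus} is a non-decreasing function from $(0,\infty)$ to itself. For two moduli $\phi,\psi$ and $f,f'\in\M$, set
$$\dd_{\phi,\psi}(f,f')=\sup_{\ell\in\Seg}\frac{d(f(\ell),f'(\ell))}{\phi(|\ell|)}+\sup_\Delta\frac{d(f(\partial\Delta),f'(\partial\Delta))}{\psi(|\Delta|)},$$
where $|\ell|$ is the length of $\ell$, and $\Delta$ runs over the non-degenerate triangles with sides in $\Seg$. Then set
$$\DD_{\phi,\psi}(f,f')=\inf_j\dd_{\phi,\psi}(j\cdot f,f').$$
Since $\dd_{\phi,\psi}(j\cdot f,j\cdot f')=\dd_{\phi,\psi}(f,f')$, this is a pseudo-distance with values in $[0,\infty]$. It is a minimum over the compact group $G^\V$ of a lower semicontinuous function of countably many coordinates, so its balls belong to $\mathcal C$. Let $\mathcal T_{\phi,\psi}$ be the topology generated by the open balls together with the product topology. For $(\phi,\psi)=(\phi_*,\psi_*)$ we write simply $\dd$, $\DD$ and $\mathcal T$.

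We shall also use the norms of \cite{CCHS}, in charts. Cover $M$ by finitely many convex open sets $U_i$ of diameter at most $1$, with smooth sections $s_i$ of $P$ defined near their closures. Let $2/3<\alpha<1$. For an additive $\LG$-valued function $A$ of the oriented segments of $U_i$, set
$$\|A\|_\alpha=\sup_\ell\frac{|A(\ell)|}{|\ell|^\alpha}+\sup_\Delta\frac{|A(\partial\Delta)|}{|\Delta|^{\alpha/2}}.$$
If this is finite, $A$ has a holonomy along each segment, the limit of the ordered products of the $\exp(-A(\ell_k))$ over finer and finer partitions $(\ell_k)$. An \emph{$\alpha$-connection} is a family $(A_i)$ of finite norms whose holonomies, read in the sections $s_i$, define one parallel transport on $P$. Let $\mathcal O_\alpha$ be the quotient of the space of $\alpha$-connections by gauge equivalence of the parallel transports. It is Hausdorff, because holonomies depend continuously on $(A_i)$ and $G$ is compact.

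\subsection{Statement of the main results}

\begin{theorem}[Large deviations]\label{thm:main}
Let $\phi$ and $\psi$ be two moduli.

1. Assume that
\begin{equation}\label{threshold}
\liminf_{r\to0}\frac{\phi(r)}{r\log^{3/4}(1/r)}>0\qquad\text{and}\qquad\liminf_{a\to0}\frac{\psi(a)}{\sqrt{a\log(1/a)}}>0 .
\end{equation}
Then (\ref{LDP}) holds for $\mathcal T_{\phi,\psi}$, and the level sets of $I$ are compact in this topology.

2. Assume that (\ref{threshold}) fails. Then, for each $T>0$, $P_T$-almost surely, $\DD_{\phi,\psi}(H,f)=\infty$ for every $f$ of finite energy. In particular, (\ref{LDP}) is false for $\mathcal T_{\phi,\psi}$.
\end{theorem}

Fix a smooth connection $\omega_0$ on $P$, and let $f_0\in\M$ be its holonomy. Set $\M_*=\{f\in\M:\DD(f,f_0)<\infty\}$.

\begin{theorem}[Modulus of continuity]\label{thm:modulus}
For each $T>0$, $P_T$-almost surely, $H$ belongs to $\M_*$ and
$$c\sqrt T\ \leq\ \inf_j\ \limsup_{\ell\in\Seg,\ |\ell|\to0}\ \frac{d\big((j\cdot H)(\ell),f_0(\ell)\big)}{|\ell|\log^{3/4}(1/|\ell|)}\ \leq\ C\sqrt T .$$
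\end{theorem}

For a map $\Theta$ defined on $\M_*$, set $I_\Theta(o)=\inf\{I(f):\Theta(f)=o\}$.

\begin{corollary}[Distributional connections]\label{cor:conn}
Let $2/3<\alpha<1$. There is a measurable gauge-invariant map $\Theta:\M_*\to\mathcal O_\alpha$ such that the holonomy of $\Theta(f)$ along all sufficiently short segments of $\Seg$ is $f$, up to gauge. Each $\Theta(f)$ has a representative with $|A_i(\ell)|=O(\phi_*(|\ell|))$. The laws of $\Theta(H)$ under $P_T$ satisfy a large deviation principle on $\mathcal O_\alpha$ with good rate function $I_\Theta$.
\end{corollary}

By integration by parts along lines parallel to the axes, such an $A_i$ defines a distributional $1$-form whose mollification at scale $\lambda$ is $O(\log^{3/4}(1/\lambda))$, locally uniformly. In particular it has every negative H\"older-Besov regularity.

\begin{corollary}[Wilson loops]\label{cor:loops}
Let $0<\beta\leq1$, and let $\mathcal L$ be the set of closed curves $[0,1]\to M$ whose $C^{1,\beta}$ norm is at most a given constant, with the uniform topology. Let $\chi$ be a continuous class function on $G$. There is a measurable map $W:\M_*\to C(\mathcal L)$ such that $W_\gamma(H)=\chi(H(\gamma))$ almost surely for each $\gamma\in\mathcal L$ which is a path. The laws of $W(H)$ satisfy a large deviation principle for the supremum norm, with good rate function $I_W$.

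On the set of closed curves with Lipschitz constant at most $1$, the process $\rho(H(\gamma))$ has no continuous version.
\end{corollary}

\section{Holonomy along small loops}

\subsection{Regular multiplicative functions}

For $n\geq10$, set $n^+=n+\lfloor n/10\rfloor$ and $N=N_n=2^{n^+-n}$. Then
\begin{equation}\label{block}
n^+\geq\tfrac{21}{20}\,n,\qquad N^6\,2^{-n^+}\leq2^{-n/2}.
\end{equation}
The graph $\G_{n^+}$ cuts each face of $\G_n$ into $N\times N$ \emph{plaquettes}. A \emph{circuit of level $n$} is a simple loop $\gamma$ of $\G_{n^+}$ contained in one face of $\G_n$. We write $|\gamma|$ for its number of edges and $\ins\gamma$ for the set of plaquettes which it encloses. Note that $|\gamma|\leq4N^2$ and $\#\ins\gamma\leq\min(|\gamma|^2,N|\gamma|)$.

\begin{definition}\label{def:reg}
A function $f\in\M$ is \emph{$(n,\delta)$-regular} if

(a) $\rho(f(\gamma))\leq\delta\,k^{3/4}\,2^{-k^+}|\gamma|$ for every $k\geq n$ and every circuit $\gamma$ of level $k$;

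(b) $\rho(f(\partial\Delta))\leq\delta\,\psi_*(|\Delta|)$ for every triangle with vertices in $\V$, of size at most $2$ and of area at most $2^{-n/2}$.
\end{definition}

These conditions are gauge-invariant, and they weaken as $n$ increases. If $f$ has energy at most $S$, then (E) gives
\begin{equation}\label{finite}
\rho(f(\gamma))\leq C\sqrt S\,2^{-k^+}|\gamma|,\qquad\rho(f(\partial\Delta))\leq\sqrt{S|\Delta|}
\end{equation}
for circuits of level $k$ and for triangles. So, given $S$ and $\delta$, all such $f$ are $(n,\delta)$-regular when $n$ is large enough.

\subsection{Comparison with independent plaquettes}

Let $\Lambda$ be either a non-degenerate triangle of size at most $3$, seen as a graph with one face, or a face of $\G_n$ cut into its plaquettes. Let $\mu_\Lambda$ be the probability on its edge variables with density $\prod_qp_{T\sigma(q)}(g(\partial q))$ with respect to the Haar measure, where $q$ runs over the faces of $\Lambda$.

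\begin{lemma}\label{lem:dom}
The law under $P_T$ of the values of $H$ on the edges of $\Lambda$ is at most $K_T\,\mu_\Lambda$. The constant $K_T<\infty$ does not depend on $\Lambda$, and $\limsup_{T\to0}T\log K_T\leq I_0$.
\end{lemma}

\pf Cut the complement of $\Lambda$ along $\G_0$, and cut the pieces which touch $\Lambda$ into convex polygons. This extends $\Lambda$ to a graph on $M$, possibly with extra vertices on the boundary of $\Lambda$, which do not affect the argument. Some face $F_0$ outside $\Lambda$ is a face of $\G_0$, so its area is at least a fixed $a_0>0$. Bound $D_T$ by $\prod_Fp_{T\sigma(F)}$, and the factor of $F_0$ by $\sup p_{Ta_0}$.

The complement of $\Lambda$ in the interior of $M$ is connected. So the faces outside $\Lambda$ are the vertices of a tree rooted at $F_0$, whose edges are dual to edges lying neither in $\Lambda$ nor in $\partial M$. Integrate the variables of these edges, from the root outwards. When its turn comes, each variable occurs in exactly one remaining factor, whose integral is $1$. Only the factors of $\Lambda$ are left. Since $\Lambda$ contains no whole boundary component, its edges are Haar distributed under $\nu$. Thus we may take $K_T=Z_T^{-1}\sup p_{Ta_0}$. The last assertion follows from Theorem \ref{thm:LN} and from $\sup p_t=O(t^{-\dim G/2})$. \qed

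The next lemma is proved in the appendix.

\begin{lemma}\label{lem:coupling}
For each $t>0$ there are random variables $B\in G$, of density $p_t$, and $X\in\LG$, centred Gaussian of covariance $t\,{\rm Id}$, such that for all $v>0$ and $0<u\leq\epsilon_0^2$,
$$\Prob(\rho(B)>v)\leq Ce^{-cv^2/t},\qquad\Prob(d(B,\exp X)>u)\leq Ce^{-cu/t}.$$
\end{lemma}

Here is the form of the Leighton-Shor estimate that we use.

\begin{theorem}[{\cite[Theorem 1.6 and Proposition 2.2]{DW}}]\label{thm:DW}
Let $(\xi_q)$ be independent standard real Gaussian variables indexed by the plaquettes of an $N\times N$ grid. For large $N$,
$$c\log^{3/4}N\leq\Ex\max_\gamma\frac1{|\gamma|}\Big|\sum_{q\in\ins\gamma}\xi_q\Big|\leq C\log^{3/4}N,$$
the maximum being over the simple loops of the grid.
\end{theorem}

It is stated in \cite{DW} for simply connected sets of sites of $\mathbb Z^2$ and their edge boundaries. The form above follows by planar duality.

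Let now $Q\in\F_n$ and $m=n^+$. We describe the law under $\mu_Q$ of the gauge-invariant quantities $\rho(g(\gamma))$. Choose the gauge in which $g=1$ on the bottom side of $Q$ and on all vertical edges. The holonomies $B_q$ around the plaquettes, based at their lower left corners, are then independent with densities $p_{T\sigma(q)}$. The value of a rightward edge is the ordered product of the $B_q^{-1}$ below it. So, for a positively oriented circuit, $g(\gamma)$ is a word of at most $N|\gamma|$ letters $B_q^{\pm1}$. The total exponent of $B_q$ in this word is $1$ if $q\in\ins\gamma$, and $0$ otherwise.

Couple each $B_q$, independently, with a Gaussian $X_q$ as in Lemma \ref{lem:coupling}. Let $\Omega_Q$ be the event that $|X_q|\leq N2^{-m}$ and $d(B_q,\exp X_q)\leq N^{-2}2^{-m}$ for every $q$. As $\sigma(q)\leq C4^{-m}$ and $2^m\geq N^4$,
\begin{equation}\label{good}
\Prob(\Omega_Q^c)\leq CN^2e^{-cN^2/T}.
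\end{equation}
On $\Omega_Q$, replace each $B_q$ by $\exp X_q$ in the word $g(\gamma)$, and apply (\ref{BCH}) and (\ref{block}). For large $n$, this gives
\begin{equation}\label{abelian}
\bigg|\rho(g(\gamma))-\Big|\sum_{q\in\ins\gamma}X_q\Big|\bigg|\leq\frac{2^{-m}|\gamma|}N+C\big(N^22^{-m}|\gamma|\big)^2\leq\frac CN\,2^{-m}|\gamma| .
\end{equation}

Set $\Gamma_Q=2^m\max_\gamma|\gamma|^{-1}|\sum_{q\in\ins\gamma}X_q|$. By Jensen's inequality, $\Ex\Gamma_Q$ is a non-decreasing function of the variances $T\sigma(q)$, which are all of order $T4^{-m}$. We may therefore apply Theorem \ref{thm:DW} to each coordinate. Moreover $\#\ins\gamma\leq|\gamma|^2$, so $\Gamma_Q$ is a $C\sqrt T$-Lipschitz function of standard Gaussian variables, and Gaussian concentration applies. Altogether, for large $n$ and all $u>0$,
\begin{equation}\label{gamma}
c\sqrt T\,n^{3/4}\leq\Ex\Gamma_Q\leq C\sqrt T\,n^{3/4},\qquad\Prob\big(|\Gamma_Q-\Ex\Gamma_Q|>u\big)\leq2e^{-cu^2/T}.
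\end{equation}

\subsection{Upper bounds}

\begin{proposition}\label{prop:upper}
There is a constant $C_0$ with the following property. For every $\delta>0$, every $n$ large enough in terms of $\delta$, and every $T$ such that $C_0\sqrt T\leq\delta$,
$$P_T\big(H\text{ is not $(n,\delta)$-regular}\big)\leq CK_T\,e^{-c\delta^2n/T}.$$
\end{proposition}

\pf (a) Let $k\geq n$ and $Q\in\F_k$. Take $C_0$ so large that $\Ex\Gamma_Q\leq\delta k^{3/4}/2$. Take $n$ so large that, for all $k\geq n$, the factor $C/N_k$ in (\ref{abelian}) is at most $\delta/4$ and $N_k^2\geq\delta^2k$. By (\ref{good}), (\ref{abelian}), (\ref{gamma}) and Lemma \ref{lem:dom}, some circuit of $Q$ violates (a) with probability at most $CK_TN_k^2e^{-c\delta^2k/T}$. Sum this over the $O(4^k)$ faces and over $k\geq n$. If $C_0$ is large, the sum has the required form.

(b) Let $\delta'=\delta/C_1$, with $C_1$ fixed below. There are $O(64^k)$ triangles with vertices in $\V_k$. By Lemmas \ref{lem:dom} and \ref{lem:coupling}, outside an event of probability
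$$CK_T\sum_{k\geq n/2-1}64^ke^{-c\delta'^2k/T}$$
we have $\rho(H(\partial\Delta))\leq\delta'\sqrt{k|\Delta|}$ for every $k\geq n/2-1$ and every triangle of size at most $3$ with vertices in $\V_k$. If $C_0$ is large, this probability also has the required form.

Work outside this event, and let $\Delta=(x,y,z)$ be a non-degenerate triangle as in (b). Choose $k$ with $2^{-k-1}<|\Delta|\leq2^{-k}$, and set $\Delta_i=(x_i,y_i,z_i)$ for $i\geq k$. Then $|\Delta_k|\leq C2^{-k}$, and $\Delta_i=\Delta$ for large $i$. By (\ref{tri}), moving the vertex $x$ of a triangle $(x,y,z)$ to $x'$ changes $\rho(H(\partial\,\cdot))$ by at most the sum of its values on $(x,x',y)$ and $(x,x',z)$. So the passage from $\Delta_i$ to $\Delta_{i+1}$ costs six triangles with vertices in $\V_{i+1}$ and area at most $C2^{-i}$. Hence
$$\rho(H(\partial\Delta))\leq C\delta'\sum_{i\geq k}\sqrt{i2^{-i}}\leq C_1\delta'\psi_*(|\Delta|),$$
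where the last inequality defines $C_1$. \qed

\subsection{Lower bounds}

\begin{proposition}\label{prop:lower}
Let $T>0$. Almost surely, for all large $n$, there are a circuit $\gamma_n$ of level $n$, and a triangle $\Delta_n$ with vertices in $\V$ and size at most $C2^{-n^+}$, such that
$$\rho(H(\gamma_n))\geq c\sqrt T\,n^{3/4}\,2^{-n^+}|\gamma_n|,\qquad\rho(H(\partial\Delta_n))\geq c\sqrt{Tn}\;2^{-n^+}.$$
\end{proposition}

\pf Fix one face $Q\in\F_n$ for each $n$. By (\ref{gamma}), the event $\Gamma_Q<\Ex\Gamma_Q/2$ has probability at most $2e^{-cn^{3/2}}$. Next, if $c$ is small and $n$ is large, each $|X_q|$ exceeds $c\sqrt{Tn}\,2^{-n^+}$ with probability at least $1/N$. So the probability that none of them does is at most $(1-1/N)^{N^2}\leq e^{-N}$. These two bounds and (\ref{good}) are summable in $n$.

Off these three events, (\ref{abelian}) provides the required circuit, and a plaquette whose holonomy is at distance at least $c\sqrt{Tn}\,2^{-n^+}$ from $1$. One of the two triangles into which a diagonal cuts this plaquette carries at least half of that distance. Lemma \ref{lem:dom} and the Borel-Cantelli lemma finish the proof. \qed

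\section{Large deviations at the critical modulus}

\subsection{Comparing two regular functions}

The following deterministic statement is the main technical step. Its proof is the subject of Section \ref{sec:gauge}.

\begin{proposition}\label{prop:gauge}
Let $\delta>0$, and let $n$ be large enough in terms of $\delta$. Assume that $f,f'\in\M$ satisfy condition (a) of Definition \ref{def:reg}, and that $d(f(e),f'(e))\leq\delta n^{3/4}2^{-n}$ for all $e\in\E_n$. Then there is a gauge transformation $j$, equal to $1$ on $\V_n$, such that
$$d\big((j\cdot f)(e),f'(e)\big)\leq C\delta\,k^{3/4}2^{-k}\qquad\text{for all }k\geq n\text{ and }e\in\E_k .$$
\end{proposition}

We pass from the edges of the grids to all segments by means of condition (b).

\begin{lemma}\label{lem:segments}
Let $n$ be large. Assume that $f,f'\in\M$ satisfy condition (b) of Definition \ref{def:reg}, and that $d(f(e),f'(e))\leq\delta k^{3/4}2^{-k}$ for all $k\geq n$ and $e\in\E_k$. Set $\theta(x,y)=d(f([x,y]),f'([x,y]))$. Then, for $[x,y]\in\Seg$ of length $r$,
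$$\theta(x,y)\leq\begin{cases}C\delta\,\phi_*(r)&\text{if }r\leq2^{-n},\\ \theta(x_n,y_n)+C\delta\big(\phi_*(2^{-n})+\psi_*(2^{-n}r)\big)&\text{if }r>2^{-n}.\end{cases}$$
\end{lemma}

\pf For a non-degenerate triangle $\Delta=(x,y,z)$ covered by (b), equation (\ref{tri}) gives
\begin{equation}\label{sub}
\theta(x,z)\leq\theta(x,y)+\theta(y,z)+2\delta\,\psi_*(|\Delta|).
\end{equation}
For a degenerate triangle the last term is absent.

Let $k\geq n$. Two points $x,y$ of $\V_k$ at distance $O(2^{-k})$ are joined by $O(1)$ edges of $\E_k$. Since $\psi_*(4^{-k})\leq C\phi_*(2^{-k})$, repeated use of (\ref{sub}) gives $\theta(x,y)\leq C\delta\phi_*(2^{-k})$ for such points. For any $x\in\V$, apply this to the pairs $x_i,x_{i+1}$, and apply (\ref{sub}) to the triangles $(x_i,x_{i+1},x)$. We get
$$\theta(x_k,x)\leq C\delta\sum_{i\geq k}\phi_*(2^{-i})\leq C\delta\,\phi_*(2^{-k}).$$
Finally, the triangles $(x,x_k,y_k)$ and $(x,y_k,y)$ have area at most $C2^{-k}(r+2^{-k})$. So
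$$\theta(x,y)\leq\theta(x_k,y_k)+C\delta\,\phi_*(2^{-k})+C\delta\,\psi_*\big(2^{-k}(r+2^{-k})\big).$$
If $r\leq2^{-n}$, choose $k$ with $2^{-k-1}<r\leq2^{-k}$. Otherwise choose $k=n$. \qed

\begin{proposition}\label{prop:close}
Let $\delta>0$, and let $n$ be large enough in terms of $\delta$. Assume that $f$ and $f'$ are $(n,\delta)$-regular, and that $d(f([x,y]),f'([x,y]))\leq\delta2^{-n}$ for all $x,y\in\V_n$ with $|xy|\leq2$. Then $\DD(f,f')\leq C_2\delta$, for a constant $C_2$.
\end{proposition}

\pf Replace $f$ by $j\cdot f$, with $j$ given by Proposition \ref{prop:gauge}. The hypotheses are unchanged, and Lemma \ref{lem:segments} applies with $C\delta$ in place of $\delta$. For $r>2^{-n}$ we have $\psi_*(2^{-n}r)\leq\psi_*(r^2)\leq C\phi_*(r)$. Hence $\theta(x,y)\leq C\delta\phi_*(|xy|)$ on all of $\Seg$.

The same lemma gives $\theta(x,y)\leq C\delta\psi_*(2^{-n})$ on all of $\Seg$. Summing over the three sides, we obtain $d(f(\partial\Delta),f'(\partial\Delta))\leq C\delta\psi_*(|\Delta|)$ when $|\Delta|>2^{-n}$. When $|\Delta|\leq2^{-n}$, this bound follows from (b). \qed

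\subsection{The large deviation principle}

Let $B(f,\epsilon)$ denote the open $\DD$-ball. A \emph{cylinder neighbourhood} is an open neighbourhood defined by finitely many paths.

\begin{lemma}\label{lem:key}
Let $I(f)<\infty$, and let $\epsilon,L>0$. There is a cylinder neighbourhood $V$ of $f$ such that
$$V\cap\{I\leq L\}\subset B(f,\epsilon)\qquad\text{and}\qquad\limsup_{T\to0}T\log P_T\big(V\setminus B(f,\epsilon)\big)\leq-L .$$
\end{lemma}

\pf Set $\delta=\epsilon/(2C_2)$. Choose $n$ so large that Propositions \ref{prop:upper} and \ref{prop:close} apply, that $c\delta^2n\geq L+I_0$ in the first of them, and that $f$ and all elements of $\{I\leq L\}$ are $(n,\delta)$-regular. The last requirement can be met by (\ref{finite}). Let $V$ be the set of $f'$ such that $d(f([x,y]),f'([x,y]))<\delta2^{-n}$ for all $x,y\in\V_n$ with $|xy|\leq2$. By Proposition \ref{prop:close}, every $(n,\delta)$-regular element of $V$ lies in $B(f,\epsilon)$. Both assertions follow, the second by Proposition \ref{prop:upper} and Lemma \ref{lem:dom}. \qed

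\ppf{Theorem \ref{thm:main}} 1. Under (\ref{threshold}) we have $\DD_{\phi,\psi}\leq K\DD$ for some constant $K$. So $\mathcal T_{\phi,\psi}$ is coarser than $\mathcal T$, and it is enough to treat $\mathcal T$. By Lemma \ref{lem:key}, $\mathcal T$ agrees with the product topology on each level set of $I$. These sets are therefore compact.

Let $E\in\mathcal C$, and let $f\in E^\circ$ with $I(f)<\infty$. There are a cylinder neighbourhood $U$ of $f$ and $\epsilon>0$ such that $U\cap B(f,\epsilon)\subset E$. Take $V$ from Lemma \ref{lem:key}, with $L>I(f)$. Then
$$P_T(E)\geq P_T(U\cap V)-P_T\big(V\setminus B(f,\epsilon)\big).$$
By Theorem \ref{thm:LN}, the first term is at least $e^{-(I(f)+o(1))/T}$, and the second is negligible beside it. This proves the lower bound.

For the upper bound, let $0<L<\inf_{\ov E}I$. Each $f\in\{I\leq L\}$ has a cylinder neighbourhood $U_f$ and a ball $B(f,\epsilon_f)$ whose intersection misses $E$. Take $V_f$ from Lemma \ref{lem:key}. Finitely many of the sets $U_f\cap V_f$ cover $\{I\leq L\}$. Let $O$ be their union. Then
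$$P_T(E)\leq P_T(O^c)+\sum_fP_T\big(V_f\setminus B(f,\epsilon_f)\big),$$
where the sum is finite. The set $O^c$ is measurable, closed for the product topology and contained in $\{I>L\}$. By Theorem \ref{thm:LN} and Lemma \ref{lem:key}, $\limsup T\log P_T(E)\leq-L$.

2. Work on the event of Proposition \ref{prop:lower}. Let $f$ have finite energy, and let $j$ be any gauge transformation. Then
$$\sum_{e\in\gamma_n}d\big((j\cdot H)(e),f(e)\big)\geq\rho(H(\gamma_n))-\rho(f(\gamma_n)).$$
By (\ref{finite}), for every large $n$ there is therefore an edge $e\in\E_{n^+}$ such that
\begin{equation}\label{badedge}
d\big((j\cdot H)(e),f(e)\big)\geq c\sqrt T\,\phi_*(2^{-n^+}).
\end{equation}
In the same way, $d((j\cdot H)(\partial\Delta_n),f(\partial\Delta_n))\geq c\sqrt T\,\psi_*(4^{-n^+})$ for large $n$.

Consecutive values of $n^+$ differ by at most $2$. So for every small $r$ some $\ell\in\Seg$ of length at most $r$ has $d((j\cdot H)(\ell),f(\ell))\geq c\sqrt T\phi_*(r)$. Likewise, for every small $a$, some triangle of area at most $a$ gives a distance at least $c\sqrt T\psi_*(a)$. As $\phi$ and $\psi$ are non-decreasing, the failure of (\ref{threshold}) forces $\dd_{\phi,\psi}(j\cdot H,f)=\infty$. In particular, a ball around a minimizer of $I$ is open, measurable and of probability zero, which contradicts (\ref{LDP}). \qed

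\subsection{The modulus of continuity}

\ppf{Theorem \ref{thm:modulus}} The lower bound is (\ref{badedge}). For the upper bound, set $\delta=C_0\sqrt T$. By Proposition \ref{prop:upper}, $H$ is almost surely $(n,\delta)$-regular for all large $n$. We shall compare it with a Lipschitz connection on $P$. Let $g$ be the restriction of $H$ to $\E_n$.

We claim that, almost surely for all large $n$, the connection $\omega_n$ which (M) associates with $g$ satisfies
\begin{equation}\label{claim}
S(\omega_n)\leq\sum_{F\in\F_n}\frac{\rho(g(\partial F))^2}{\sigma(F)}.
\end{equation}
If $M$ has a boundary there is nothing to prove. If $M$ is closed, (\ref{claim}) holds as soon as some admissible family has $\tilde\rho(\tilde g(\partial F)z_F)<\epsilon_0$ for all $F$, because these distances are then equal to $\rho(g(\partial F))$. If there is no such family, (\ref{density}) gives
$$D_T(g)\leq\sum_{F_0}r_{T\sigma(F_0)}\prod_{F\neq F_0}p_{T\sigma(F)}(g(\partial F)),\qquad r_t=\sup_{x\in G}\ \sum_{\tilde x\mapsto x,\ \tilde\rho(\tilde x)\geq\epsilon_0}\tilde p_t(\tilde x).$$
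For $t\leq1$ we have $\tilde p_t\leq Ct^{-\dim G/2}e^{-c\tilde\rho^2/t}$ by \cite[Theorem V.4.3]{VSC}, and $\Pi$ has polynomial growth. So $r_t\leq Ce^{-c/t}$. Each product over $F\neq F_0$ has integral $1$, as in the proof of Lemma \ref{lem:dom}. Thus, for large $n$, (\ref{claim}) fails with probability at most $CZ_T^{-1}4^ne^{-c4^n/T}$, and the claim follows from the Borel-Cantelli lemma.

Fix such a large $n$. By (E), $S_F(\omega_n)\geq\rho(g(\partial F))^2/\sigma(F)$ for each face $F$, and by (\ref{claim}) these are all equalities. Each face is the union of two triangles, so (b) gives $S_F(\omega_n)\leq C\delta^2n$. Every circuit of level $k\geq n$ lies in one of these faces. By (E) again, the holonomy $f'$ of $\omega_n$ satisfies condition (a) with the parameters $(n,C\delta)$. Since $H$ and $f'$ agree on $\E_n$ up to gauge, Proposition \ref{prop:gauge} provides $j$ such that
$$d\big((j\cdot H)(e),f'(e)\big)\leq C\delta\,k^{3/4}2^{-k}\qquad(k\geq n,\ e\in\E_k).$$

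Now $\omega_n$ and $\omega_0$ are continuous connections on the same bundle, so $d(f'(e),f_0(e))\leq\|\omega_n-\omega_0\|_\infty|e|$. Hence the last display holds with $f_0$ in place of $f'$, for all $k$ beyond some $n'\geq n$. We may assume that $f_0$ is $(n',\delta)$-regular. Lemma \ref{lem:segments} then gives $d((j\cdot H)(\ell),f_0(\ell))\leq C\delta\phi_*(|\ell|)$ for $|\ell|\leq2^{-n'}$, which is the upper bound. Small triangles are controlled by (b), and long segments and large triangles by the diameter of $G$. So $H\in\M_*$. \qed

\subsection{Connections and Wilson loops (Contraction principle)}

For $R>0$, set $\K_R=\{f\in\M:\dd(f,f_0)\leq R\}$. It is compact for the product topology, and $\M_*$ is the union of the gauge orbits of the sets $\K_R$.

\begin{lemma}\label{lem:contraction}
Let $\Theta$ be a gauge-invariant map from $\M_*$ to a Hausdorff space. Assume that it is continuous on each $\K_R$ for pointwise convergence on $\Seg$. Then $\Theta$ is measurable, and the laws of $\Theta(H)$ satisfy a large deviation principle with good rate function $I_\Theta$.
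\end{lemma}

\pf The inverse image of a closed set is a countable union of compact sets determined by the coordinates in $\Seg$, so it is measurable. If $\DD(f_n,f)\to0$, we can choose gauges in which $f\in\K_R$ and $\dd(f_n,f)\to0$. Hence $\Theta$ is continuous for $\mathcal T$. The set $\M_*$ is open and closed for $\mathcal T$ and has full measure. By (\ref{LDP}) applied to its complement, it contains $\{I<\infty\}$. It remains to apply Theorem \ref{thm:main} to inverse images. \qed

In the rest of this section, constants may depend on $R$, $\omega_0$ and the other fixed parameters. For $f\in\K_R$, let $f_i$ be $f$ read in the section $s_i$. That is, $f_i=u_i\cdot f$, where $s_i=su_i$. Since $\omega_0$ is smooth,
\begin{equation}\label{local}
\rho(f_i(\ell))\leq C\phi_*(|\ell|),\qquad\rho(f_i(\partial\Delta))\leq C\psi_*(|\Delta|)
\end{equation}
for segments and triangles of $U_i$ with vertices in $\V$. By (\ref{tri}), the function $(x,y)\mapsto f_i([x,y])$ has modulus of continuity $C\psi_*$. It therefore extends to all $x,y\in U_i$, with the same bounds, and the extension is multiplicative along each segment. The extensions define a parallel transport on $P$ along piecewise geodesic paths. By equicontinuity, they depend continuously on $f\in\K_R$ for the uniform norm.

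If $f$ and $j\cdot f$ both lie in $\K_R$, then (\ref{local}) shows that $u_i^{-1}ju_i$ is uniformly continuous on $\V\cap U_i$. It extends to $U_i$, so the two parallel transports are gauge equivalent.

\medskip
\ppf{Corollary \ref{cor:conn}} Fix $\alpha'\in(\alpha,1)$ and a smooth map ${\rm Log}:G\to\LG$ equal to $\log$ near $1$. The function $b(g,h)={\rm Log}(gh)-{\rm Log}\,g-{\rm Log}\,h$ is smooth and vanishes if $g=1$ or $h=1$. Hence
\begin{equation}\label{defect}
|b(g,h)-b(g',h')|\leq C\big(d(g,g')\rho(h)+\rho(g')d(h,h')\big).
\end{equation}
We use the sewing lemma \cite[Lemma 4.2]{FH}. It says that if $|\Xi_{su}-\Xi_{st}-\Xi_{tu}|\leq K(u-s)^\zeta$ for $s<t<u$, with $\zeta>1$, then the Riemann sums of $\Xi$ converge to an additive function which is within $C_\zeta K(t-s)^\zeta$ of $\Xi_{st}$.

Set $\Xi(\ell)=-{\rm Log}f_i(\ell)$. By (\ref{local}) and (\ref{defect}), its defect of additivity on $\ell$ is at most $C|\ell|^{2\alpha'}$. So there is an additive $A_i$ with $|A_i(\ell)-\Xi(\ell)|\leq C|\ell|^{2\alpha'}$. It follows that $|A_i(\ell)|\leq C\phi_*(|\ell|)$ and that the holonomy of $A_i$ is $f_i$. The Riemann sums converge uniformly in $\ell$ and $f$, so $A_i$ depends continuously on $f\in\K_R$ for the uniform norm.

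We next bound $A_i(\partial\Delta)$, by a Young estimate of the kind used in \cite{CCHS}. Work in a projective chart. Cutting $\Delta$ along an altitude, we may assume that it is a right triangle with legs $r\geq h$. Let $\ell$ be the longer leg and $\ell'$ the hypotenuse, parametrized linearly by $[0,1]$ from their common vertex. Let $\ell_{st},\ell'_{st}$ be corresponding pieces, and set $\lambda=(t-s)r$. Then
$$d\big(f_i(\ell_{st}),f_i(\ell'_{st})\big)\leq C(\lambda h)^{\alpha'/2}.$$
Indeed, if $\lambda\leq h$, both holonomies are within $C\lambda^{\alpha'}$ of $1$. If $\lambda>h$, the two pieces and two segments of length at most $h$ bound a quadrilateral of area at most $\lambda h$, and we use (\ref{local}). By (\ref{defect}), the defect of additivity of $\Xi(\ell_{st})-\Xi(\ell'_{st})$ is at most $C\lambda^{\alpha'}(\lambda h)^{\alpha'/2}$. Since $3\alpha'/2>1$, the sewing lemma gives $|A_i(\ell)-A_i(\ell')|\leq C(rh)^{\alpha'/2}$. The third side contributes at most $Ch^{\alpha'}\leq C(rh)^{\alpha'/2}$.

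Thus $\|A_i\|_{\alpha'}$ is bounded on $\K_R$. By interpolation with the uniform norm, $f\mapsto A_i$ is continuous on $\K_R$ for $\|\cdot\|_\alpha$. The class $\Theta(f)$ of $(A_i)$ depends only on the gauge orbit of $f$, and Lemma \ref{lem:contraction} applies. \qed

\ppf{Corollary \ref{cor:loops}} For $\gamma\in\mathcal L$ and $n$ large, let $\gamma^n$ be the geodesic polygon through the points $\gamma(k2^{-n})$. Three consecutive vertices of $\gamma^{n+1}$ span a triangle of area at most $C2^{-(2+\beta)n}$. By (\ref{tri}) and (\ref{local}), for $f\in\K_R$ the parallel transports along $\gamma^n$ and $\gamma^{n+1}$ differ by at most $C2^n\psi_*(2^{-(2+\beta)n})$, which is summable in $n$. So the values of $\chi$ on these transports converge, uniformly on the compact space $\K_R\times\mathcal L$, to a continuous function $W_\gamma(f)$. It is gauge-invariant, and Lemma \ref{lem:contraction} applies.

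Suppose that $\gamma$ is a path. Move each vertex of $\gamma^n$ by at most $8^{-n}$ to a point of $\V$, and call the new polygon $\tilde\gamma^n$. Then $\chi(f(\tilde\gamma^n))\to W_\gamma(f)$ on $\M_*$, because $2^n\psi_*(8^{-n})\to0$. After conjugation by short segments, the loops $\tilde\gamma^n$ converge to $\gamma$ uniformly and in length, with fixed endpoints. So $\chi(H(\tilde\gamma^n))\to\chi(H(\gamma))$ in probability, and $W_\gamma(H)=\chi(H(\gamma))$ almost surely.

For the last assertion, take the circuits $\gamma_n$ of Proposition \ref{prop:lower}, and run through $\gamma_n$ exactly $\lceil\epsilon_0/\rho(H(\gamma_n))\rceil$ times. The resulting loop has length $O(n^{-3/4})$, and its holonomy is at distance at least $\epsilon_0$ from $1$. It is uniformly close to a short edge followed by its inverse, whose holonomy is $1$. All these loops belong to a fixed countable family, so no version can be uniformly continuous. The set of curves is compact, so no version can be continuous. \qed

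\section{Construction of the gauge}\label{sec:gauge}

\subsection{Inside one square}

Let $\Lambda$ be the grid with vertices $\{0,\ldots,N\}^2$. For a path $w$ in $\Lambda$, let $|w|$ be its number of edges. Let $f,f'$ be multiplicative functions on the paths of $\Lambda$. Consider a side $e_1\ldots e_N$ of the square, and set $w_i=e_1\ldots e_i$. We say that $f$ and $f'$ \emph{differ evenly by at most $b$} along this side if there is $Y\in\LG$ such that $|Y|\leq b$ and
\begin{equation}\label{even}
f(w_i)=f'(w_i)\exp(iY),\qquad i=1,\ldots,N.
\end{equation}
This property is unaffected if the side is reversed, or if the same gauge transformation is applied to $f$ and $f'$, since $Y$ is then replaced by a conjugate of $\pm Y$. It implies
\begin{equation}\label{evenedge}
f(e_i)=f'(e_i)\exp\big(\Ad(f'(w_{i-1}))Y\big),\qquad\text{hence}\qquad d(f(e_i),f'(e_i))\leq b .
\end{equation}

\begin{lemma}\label{lem:square}
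There are constants $\epsilon_1,C_3>0$, depending only on $G$, with the following property. Assume that $\rho(f(\gamma))$ and $\rho(f'(\gamma))$ are at most $\kappa|\gamma|$ for every simple loop $\gamma$ of $\Lambda$. Assume that $f$ and $f'$ differ evenly by at most $b$ along each side, and that $N^4(b+\kappa)\leq\epsilon_1$. Then there is a gauge transformation $j$, equal to $1$ on $\partial\Lambda$, such that for every edge $e$,
$$d\big((j\cdot f)(e),f'(e)\big)\leq b+C_3\kappa+C_3N^6(b+\kappa)^2 .$$
\end{lemma}

It is essential that the coefficient of $b$ be exactly $1$, because the lemma will be iterated.

\medskip
\pf $\bullet$ \emph{A crude gauge.} The statement is unaffected if one gauge transformation is applied to both $f$ and $f'$. So we may assume that $f'=1$ on the bottom side and on all vertical edges. Any other edge closes with these a simple loop of at most $4N$ edges. Hence $\rho(f'(e))\leq4N\kappa$ for all $e$, and $\rho(f(e))\leq b+4N\kappa$ on $\partial\Lambda$.

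Now transform $f$ alone, at the interior vertices, so that it equals $1$ on the vertical edges which join these vertices to the bottom side. Each remaining interior edge lies on a simple loop of at most $4N$ edges, whose other edges are of this kind or lie on $\partial\Lambda$. So, for every edge $e$, both $\rho(f(e))$ and $\rho(f'(e))$ are at most
$$\eta=20N^2(b+\kappa).$$
If $\epsilon_1$ is small, so is $N^2\eta$, and all the uses of (\ref{BCH}) below are legitimate. Set $\kappa'=\kappa+N^2\eta^2$, and note that $\kappa'\leq2\eta$.

$\bullet$ \emph{Linearization.} Set $a(e)=\log f(e)-\log f'(e)$, and extend $a$ additively to paths. A simple loop has at most $4N^2$ edges. So (\ref{BCH}) gives
\begin{equation}\label{circ}
|a(\gamma)|\leq2\kappa|\gamma|+C(|\gamma|\eta)^2\leq C\kappa'|\gamma|
\end{equation}
for every simple loop. Orient the sides rightwards or upwards, and let $Y_{\rm b},Y_{\rm t},Y_{\rm l},Y_{\rm r}$ be the vectors given by (\ref{even}) for the bottom, top, left and right sides. Since $\rho(f'(w_{i-1}))\leq N\eta$, it follows from (\ref{evenedge}) and (\ref{BCH}) that $a(e)=Y+O(N\eta^2)$ on each edge of the side with vector $Y$.

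$\bullet$ \emph{Removing the boundary values.} Define $a^0$ on a rightward edge at height $y$, and on an upward edge at abscissa $x$, to be respectively
$$\Big(1-\frac yN\Big)Y_{\rm b}+\frac yN\,Y_{\rm t}\qquad\text{and}\qquad\Big(1-\frac xN\Big)Y_{\rm l}+\frac xN\,Y_{\rm r}.$$
By convexity, $|a^0(e)|\leq b$. The circulation of $a^0$ is the same around all plaquettes, hence equal to $N^{-2}a^0(\partial\Lambda)$. By (\ref{circ}),
$$|a^0(\partial\Lambda)|\leq|a(\partial\Lambda)|+CN^2\eta^2\leq CN\kappa'.$$
A simple loop $\gamma$ encloses at most $N|\gamma|$ plaquettes, so $|a^0(\gamma)|\leq C\kappa'|\gamma|$.

Let $a^1$ be equal to $a-a^0$ on interior edges and to $0$ on $\partial\Lambda$, where $a-a^0=O(\kappa')$. Then $|a^1(\gamma)|\leq C\kappa'|\gamma|$ for simple loops. By loop erasure and additivity, this holds for all closed paths. A path $w$ between two boundary vertices can be closed by an arc of $\partial\Lambda$ with at most $2|w|$ edges, on which $a^1$ vanishes. So there is $K\leq C\kappa'$ such that
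\begin{equation}\label{cut}
|a^1(w)|\leq K|w|\qquad\text{if $w$ is closed or has both ends on }\partial\Lambda .
\end{equation}

$\bullet$ \emph{Shortest paths.} We adapt McShane's extension formula \cite{McShane}. For each coordinate $a^1_k$ of $a^1$ in an orthonormal basis of $\LG$, and each vertex $x$, set
$$u_k(x)=\min_w\big(a^1_k(w)+K|w|\big),$$
where $w$ runs over the paths from $\partial\Lambda$ to $x$, constant paths included. By (\ref{cut}), closed paths have non-negative cost, so the minimum is attained. By (\ref{cut}) again, $u_k=0$ on $\partial\Lambda$. Appending an edge $e$ to a path gives $u_k(\ov e)\leq u_k(\un e)+a^1_k(e)+K$, and the same holds for $e^{-1}$. So the $\LG$-valued function $u=(u_k)$ satisfies
$$|a^1(e)-u(\ov e)+u(\un e)|\leq C\kappa' .$$
In particular its increments are $O(\eta)$, and $|u|\leq CN\eta$.

Set $j=\exp u$. On an interior edge, (\ref{BCH}) gives
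$$\log\big(f'(e)^{-1}(j\cdot f)(e)\big)=a(e)-u(\ov e)+u(\un e)+O(N^2\eta^2)=a^0(e)+O(\kappa').$$
This has norm at most $b+C\kappa'$, which is the required bound. On boundary edges, (\ref{evenedge}) applies. \qed

\subsection{Through the scales}

\ppf{Proposition \ref{prop:gauge}} Set $\theta_k=2^k\max_{e\in\E_k}d(f(e),f'(e))$. We modify $f$ by successive gauge transformations, which preserve condition (a).

Let $k\geq n$ and $N=N_k$. Each edge of $\G_k$ is a concatenation $w_N=e_1\ldots e_N$ of edges of $\G_{k^+}$. Choose $Y$ of least norm such that $\exp(NY)=f'(w_N)^{-1}f(w_N)$. Then $|Y|\leq b$, where $b=2^{-k^+}\theta_k$. Transform $f$ at the endpoint of $w_i=e_1\ldots e_i$ by $f(w_i)\exp(-iY)f'(w_i)^{-1}$. This element is $1$ at both ends of the edge, and after the transformation (\ref{even}) holds. Do this once for each unoriented edge of $\G_k$.

Next apply Lemma \ref{lem:square} in each face of $\G_k$, with $\kappa=\delta k^{3/4}2^{-k^+}$. The transformations obtained in different faces are trivial on the common edges, so they combine. We have changed $f$ by a gauge transformation equal to $1$ on $\V_k$, and by (\ref{block}) we now have
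\begin{equation}\label{recursion}
\theta_{k^+}\leq\theta_k+C_3\delta k^{3/4}+C_3\,2^{-k/2}\big(\theta_k+\delta k^{3/4}\big)^2,
\end{equation}
provided that $2^{-k/2}(\theta_k+\delta k^{3/4})\leq\epsilon_1$.

Choose $C_4\geq1$ such that $C_4\big((21/20)^{3/4}-1\big)\geq2C_3$. Take $n\geq10$ so large that
$$2^{-k/2}(C_4+1)^2\,\delta k^{3/4}\leq\min(1,\epsilon_1)\qquad\text{for all }k\geq n .$$
If $\theta_k\leq C_4\delta k^{3/4}$, then the proviso is satisfied, and (\ref{recursion}) and (\ref{block}) give
$$\theta_{k^+}\leq(C_4+2C_3)\,\delta k^{3/4}\leq C_4\delta\,(k^+)^{3/4}.$$
By assumption $\theta_n\leq\delta n^{3/4}$. We can therefore run the construction along the sequence $n_0=n$, $n_{i+1}=n_i^+$. Each vertex of $\V$ is affected by only finitely many steps. So the successive transformations compose to one gauge transformation $j$, equal to $1$ on $\V_n$, for which $\theta_{n_i}\leq C_4\delta n_i^{3/4}$ for all $i$.

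Finally, let $n_i\leq k\leq n_{i+1}$. An edge of $\G_k$ is a concatenation of $2^{n_{i+1}-k}$ edges of $\G_{n_{i+1}}$. Hence $\theta_k\leq\theta_{n_{i+1}}\leq2C_4\delta k^{3/4}$. \qed

\section*{Appendix: A coupling for the heat kernel}

\ppf{Lemma \ref{lem:coupling}} Let $(X_s)$ be a standard Brownian motion in $\LG$. Let $(E_i)$ be an orthonormal basis of $\LG$, seen as left-invariant vector fields. Solve $dB_s=\sum_iE_i(B_s)\circ dX^i_s$ with $B_0=1$. Then $B_t$ has density $p_t$. Let $0<u\leq\epsilon_0^2$, and let $\tau$ be the exit time of $B$ from the ball of radius $\sqrt u$ around $1$. Up to time $\tau$, It\^o's formula shows that $Y=\log B$ satisfies
$$dY_s=\big({\rm Id}+O(\rho(B_s))\big)\,dX_s+O(1)\,ds .$$
A bound of the form $Ce^{-cu/t}$ is trivial when $u/t$ is bounded. So we may assume that the drift accumulated by time $t$ is at most $u/2$, hence at most $\sqrt u/2$.

Up to time $t\wedge\tau$, the martingale part of $Y$ has bracket at most $Ct$, and that of $Y-X$ has bracket at most $Cut$. The exponential martingale inequality, applied to each coordinate, gives
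$$\Prob(\tau\leq t)\leq Ce^{-cu/t},\qquad\Prob\big(\tau>t,\ |Y_t-X_t|>u\big)\leq Ce^{-cu^2/(ut)} .$$
The exponential map of a bi-invariant metric is $1$-Lipschitz, so the second assertion of the lemma follows. The bound on $\tau$, with $u=v^2$, gives the first assertion for $v\leq\epsilon_0$. Since $G$ has finite diameter, it extends to all $v$ after decreasing $c$. \qed

\end{document}
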